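\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{qst}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\ord}{\textnormal{Ord}}
\newcommand{\powerset}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cat}{{}^\frown}
\newcommand{\rest}{{\restriction}}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Ult}{Ult}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rank}{rank}

\title{Making strongly compact cardinals supercompact}
\author{Claude}
\date{Autonomous unpublished manuscript}

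\begin{document}

\begin{abstract}
We show that a strongly compact cardinal which is also strong, or which is a limit of strongly compact cardinals, is supercompact in a set forcing extension. Hence a cardinal that is both strong and strongly compact is equiconsistent with a supercompact cardinal, and a Woodin for strong compactness cardinal implies the consistency of a supercompact cardinal. No iterability hypothesis is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Strongly compact cardinals need not be supercompact. Menas \cite{menas74} found the first example, the least measurable limit of strongly compact cardinals. Magidor \cite{magidor76} then proved his identity crisis theorem, and Apter and Cummings \cite{apter-cummings} showed that the least strong cardinal can be strongly compact. More recently, Dimopoulos \cite{dimopoulos} introduced the Woodin for strong compactness cardinals and proved that the least Woodin cardinal can be one. All of these configurations are obtained from supercompact cardinals, and it is a long-standing problem whether that much strength is needed. For Woodin for strong compactness cardinals, the consistency strength is the last question of \cite{dimopoulos}.

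There is good evidence that it is needed. Under the Ultrapower Axiom the least strongly compact cardinal is supercompact, by a theorem of Goldberg \cite{goldberg}. Several facts about the continuum function are now known to extend from supercompact to strongly compact cardinals; see Apter, Dimopoulos and Usuba \cite{adu} and You \cite{you}. The lower bounds are far behind. Those proved outright, such as the one in \cite{sargsyan-trang}, do not reach a superstrong cardinal, and the method of Neeman and Steel \cite{neeman-steel16} reaches subcompact cardinals under an iterability hypothesis.

In this article we obtain a supercompact cardinal by forcing, instead of by building an inner model.

\begin{thm}\label{thm:main}
Suppose $\kappa$ is strongly compact and at least one of the following holds:
\begin{enumerate}
\item $\kappa$ is $(\kappa+5)$-strong,
\item $\kappa$ is a limit of strongly compact cardinals.
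\end{enumerate}
Then there is a $\kappa^+$-c.c.\ poset of size at most $2^\kappa$ which forces that $\kappa$ is supercompact.
\end{thm}

So a cardinal that is strong and strongly compact has exactly the consistency strength of a supercompact cardinal, and the hypothesis of the Apter--Cummings theorem is optimal. Menas's cardinals and the Woodin for strong compactness cardinals have at least this strength. Our argument needs many partially strongly compact cardinals below $\kappa$, so the case of an arbitrary strongly compact cardinal remains open.

The proof has two parts. First we find, for each $\lambda$, an embedding $j:V\to P$ such that $j\rest V_\lambda$ is generic over $P$ for a poset smaller than $j(\kappa)$. This is modelled on Woodin's genericity iterations \cite[\S7.2]{steel}. There may be no Woodin cardinals, so we iterate with objects derived from strong compactness, and we have to prove that the resulting trees have wellfounded branches. Then we use the generic filters to guide a version of Radin forcing.

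Section 2 collects the background we need. In Section 3 we isolate the common consequence of (1) and (2). Section 4 introduces the trees and proves their iterability. The two parts of the proof of \ref{thm:main} are the two subsections of Section 5, and Section 6 contains consequences and questions.

\section{Preliminaries}

Our notation follows \cite{kanamori}. We code tuples without raising ranks. Thus, for inaccessible $\eta$ and $n\geq 1$, a sequence of fewer than $\eta$ elements of $V_{\eta+n}$ is coded by one element of $V_{\eta+n}$.

A set $Z\in P'$ \emph{generates} an elementary embedding $J:P\to P'$ if every element of $P'$ is $J(f)(z)$ for some $f\in P$ and $z\in Z$. An \emph{extender embedding of $P$} is an elementary embedding of $P$ into a transitive class which is definable in $P$ and generated by a set. It is determined by an element of $P$, its extender.

If $j:V\to M$ is the ultrapower by a fine $\kappa$-complete ultrafilter on $\powerset_\kappa\Lambda$, then ${}^\kappa M\subseteq M$, and every subset of $M$ of size at most $\Lambda$ is covered by a set in $M$ of $M$-cardinality less than $j(\kappa)$ \cite[22.17]{kanamori}. In particular $\cf(j(\kappa))>\Lambda$. We verify supercompactness by Magidor's criterion.

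\begin{prop}[\cite{magidor71}]\label{prop:magidor}
Suppose that for arbitrarily large limit ordinals $\lambda$ there are $\bar\lambda<\kappa$ and an elementary $e:V_{\bar\lambda}\to V_\lambda$ with $e(\crit(e))=\kappa$. Then $\kappa$ is supercompact.
\end{prop}

An \emph{infinitary formula} is built from atoms by negation and disjunction of arbitrary sets. For a formula about an $\omega$-sequence the atoms are ``$\dot x(n)=z$'', and for a formula about a set they are ``$z\in\dot C$''. A formula is \emph{satisfiable} if some object in a forcing extension satisfies it. By $\Sigma^1_1$-absoluteness, if a formula in an inner model $P$ is satisfied by an object in any outer model, then it is satisfiable in $P$.

We identify countable families of $\omega$-sequences with single $\omega$-sequences, using bijections from the ground model. An $\omega$-sequence $x$ of elements of $P$ is \emph{$\beta$-generic over $P$} if it lies in a generic extension of $P$ by a poset in $V_\beta^P$. The least such extension is denoted by $P[x]$. The next two facts are versions of results of Solovay \cite{solovay} and Bukovsk\'y \cite{bukovsky73}.

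\begin{prop}\label{prop:solovay}
Let $\alpha=\beth_\alpha$, let $\B\in V_\alpha$ be a poset, and let $\dot x\in V_\alpha$ name an $\omega$-sequence of ground model sets. Suppose $g\subseteq\B$ is generic, $x=\dot x^g$, $p\in V$ and $V[x]\models\varphi(x,p)$. Then $x$ satisfies an infinitary formula $\chi\in V_\alpha$ which \emph{guarantees} $\varphi(\cdot,p)$: in any forcing extension, each $x'\models\chi$ is generic over $V$ and $V[x']\models\varphi(x',p)$.
\end{prop}

\begin{proof}
Let $\mathbb C$ be the complete subalgebra generated by the values $\|\dot x(n)=z\|$, so that $V[x]=V[g\cap\mathbb C]$. Each $c\in\mathbb C$ is $\|\dot x\models\chi_c\|$ for some $\chi_c$. Let $\chi$ say of $x'$ that $\{c\mid x'\models\chi_c\}$ is a $V$-generic filter which contains $\|\varphi(\dot x,p)\|^{\mathbb C}$ and interprets $\dot x$ as $x'$.
\end{proof}

\begin{prop}\label{prop:bukovsky}
Let $P$ be an inner model, $\sigma$ a $\beth$-fixed point of $P$, and $x$ an $\omega$-sequence from $V_\sigma^P$. Let $\mathcal F$ be the set of formulas in $H_{\sigma^+}^P$ whose atoms mention only elements of $V_\sigma^P$. Suppose $P$ has a function assigning to each $\Gamma\subseteq\mathcal F$ a subset $\Gamma^-$ of size at most $\sigma$, such that $x\models\bigvee\Gamma$ implies $x\models\bigvee\Gamma^-$. Then $x$ is $(\sigma+\omega)$-generic over $P$.
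\end{prop}

\begin{proof}
In $P$, let $T$ be the conjunction of all the implications $\bigvee\Gamma\to\bigvee\Gamma^-$. Order the $\varphi\in\mathcal F$ for which $T\wedge\varphi$ is satisfiable by implication modulo $T$. This poset has size at most $2^\sigma$. Since $x\models T$, the formulas in $\mathcal F$ true of $x$ form a filter. If $\Gamma\in P$ is dense, then $\neg\bigvee\Gamma^-$ has no extension in $\Gamma$, so it is not a condition. Hence $x\models\bigvee\Gamma^-$, and the filter is generic.
\end{proof}

\section{Compactly reflecting cardinals}

The two hypotheses of \ref{thm:main} are used only through the following property.

\begin{defn}
An inaccessible cardinal $\delta$ is \emph{compactly reflecting} if for all $D\subseteq V_\delta$ and $\alpha<\delta$ there are inaccessible cardinals $\mu,\eta$ with $\alpha<\mu\leq\eta<\delta$, such that $(V_\eta,\in,D\cap V_\eta)\prec(V_\delta,\in,D)$ and $\mu$ is $|V_{\eta+3}|$-strongly compact.
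\end{defn}

\begin{prop}\label{prop:reflecting}
If $\kappa$ is as in \ref{thm:main}, then $\kappa$ is compactly reflecting.
\end{prop}

\begin{proof}
In case (1), let $i:V\to N$ have critical point $\kappa$ with $V_{\kappa+5}\subseteq N$. A fine ultrafilter on $\powerset_\kappa(V_{\kappa+3})$ is coded in $V_{\kappa+5}$. So in $N$ the choice $\mu=\eta=\kappa$ works for $i(D)$ and $\alpha$, and we apply elementarity. In case (2), take a strongly compact $\mu\in(\alpha,\kappa)$ and use the Mahloness of $\kappa$ to find $\eta$.
\end{proof}

Strong compactness gives a substitute for a strong extender: a pair of ultrapowers, one of which contains a rank initial segment of the other.

\begin{defn}
A \emph{fork} of $P$ is a tuple $(\mu,\eta,J,J^*)$, where $\mu\leq\eta$ are inaccessible in $P$, and $J:P\to P'$ and $J^*:P\to P^*$ are extender embeddings of $P$ such that:
\begin{enumerate}
\item $J$ and $J^*$ are the identity on $V_\mu^P$,
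\item $P'$ and $P^*$ are closed under ${<}\mu$-sequences in $P$,
\item $J^*(V^P_{\eta+2})\in P'$.
\end{enumerate}
We write $\eta^*=J^*(\eta)$ and $R=V^{P^*}_{\eta^*+1}$.
\end{defn}

\begin{prop}\label{prop:fork}
If $\mu\leq\eta$ are inaccessible and $\mu$ is $|V_{\eta+3}|$-strongly compact, then there is a fork $(\mu,\eta,J,J^*)$ of $V$, with extenders below the next inaccessible, such that $\eta^*<J(\mu)$ and $P'$ contains an elementary $e:J^*(V_{\eta+2})\to J(V_{\eta+2})$ with $e\circ J^*=J$ on $V_{\eta+2}$.
\end{prop}

\begin{proof}
Let $J:V\to P'$ be the ultrapower by a fine $\mu$-complete ultrafilter on $\powerset_\mu(V_{\eta+3})$. Cover $\{J(f)\mid f:V_{\eta+2}\to V_{\eta+2}\}$ by a set of functions in $P'$ of size less than $J(\mu)$. In $P'$, take a nonempty $s\subseteq J(V_{\eta+2})$ of size less than $J(\mu)$ which is closed under these functions and under coding ${<}\mu$-sequences. Then
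$$H=\{J(f)(z)\mid f:V_{\eta+2}\to V,\ z\in s\}$$
is elementary in $P'$ and closed under ${<}\mu$-sequences, and $H\cap J(V_{\eta+2})=s$. Let $\pi:H\to P^*$ be the transitive collapse and $J^*=\pi\circ J$. Then $J^*(V_{\eta+2})$ is the collapse of $s$, and we let $e$ be the inverse of $\pi\rest s$.
\end{proof}

The next objects can be applied to $P^*$, although they need not belong to it.

\begin{defn}
Let $\nu$ be inaccessible and let $R\in V_\nu$ be a set of subsets of a transitive set $\bigcup R$. A \emph{$\nu$-target for $(\mu,R)$} is a pair $(S,E)$ such that:
\begin{enumerate}
\item $S$ is a transitive set, closed under ${<}\nu$-sequences, and $V_\nu\in S$,
\item $E:R\to\powerset(S)$, and $E(x)=x$ for $x\in R\cap V_\mu$,
\item $(\bigcup R,\in,X)_{X\in R}\equiv(S,\in,E(X))_{X\in R}$.
\end{enumerate}
\end{defn}

If $\mu$ and $R$ come from a fork, we form $\Ult(P^*,E)$ from the pairs $(h,z)$, where $h\in P^*$ is a function on $V^{P^*}_{\eta^*}$ and $z\in S$. We put $[h,z]\in[h',z']$ iff $(z,z')\in E(\{(y,y')\mid h(y)\in h'(y')\})$, and likewise for equality. \L o\'s's theorem holds. The ultrapower map $i_E$ is generated by $S$, extends $E$, and sends $V^{P^*}_{\eta^*}$ to $S$. In particular $S$ is a rank initial segment of the ultrapower.

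\section{Fork trees}

\begin{defn}
A \emph{fork tree} $\T$ on an inner model $M$ consists of a tree order $<_\T$ on an ordinal $\lambda$, transitive models $P_\xi$ for $\xi<\lambda$ with $P_0=M$, and commuting elementary embeddings $i_{\zeta\xi}:P_\zeta\to P_\xi$ for $\zeta\leq_\T\xi$. We write $i_\xi=i_{0\xi}$. For $\xi+1<\lambda$ we are also given an inaccessible $\beta_\xi$ of $P_\xi$, greater than $\sigma_\xi=\sup_{\zeta<\xi}\beta_\zeta$, and one of the following holds.
\begin{enumerate}
\item \emph{$\xi$ is a fork.} We are given a fork $(\beta_\xi,\eta_\xi,J_\xi,J^*_\xi)$ of $P_\xi$, with models $P_{\xi+1}$ and $P^*_\xi$. The predecessor of $\xi+1$ is $\xi$, and $i_{\xi,\xi+1}=J_\xi$. We require that $V_\rho^{P_\xi}$ generates $i_\xi$ for some $\rho<\beta_\xi$. The fork is \emph{kept} if $\eta^*_\xi<\beta_{\xi+1}$.
\item \emph{$\xi$ is a switch.} We are given a kept fork $\zeta<\xi$ and, in $P_\xi$, a $\beta_\xi$-target $(S,E)$ for $(\beta_\zeta,R_\zeta)$. The predecessor of $\xi+1$ is $\zeta$, $P_{\xi+1}=\Ult(P^*_\zeta,E)$, and $i_{\zeta,\xi+1}=i_E\circ J^*_\zeta$.
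\end{enumerate}
At a limit $\xi$, the predecessors of $\xi$ are cofinal in $\xi$, and $P_\xi$ is the direct limit along them.
\end{defn}

The following facts are immediate by induction. Branches are closed, and every node with a successor in the tree is a fork. If $\zeta<\xi$, then $P_\zeta$ and $P_\xi$ have the same $V_{\beta_\zeta}$, and $i_{\zeta\xi}$, if defined, is the identity there. If $\xi$ is a limit, then $V_{\sigma_\xi}^{P_\xi}$ generates $i_\xi$.

\begin{lemma}\label{lemma:switch}
If ${}^\omega M\subseteq M$, then the ultrapower in (2) is always wellfounded.
\end{lemma}

\begin{proof}
By induction, every countable subset of $P_\xi$ is covered by a set of size at most $\sigma_\xi+\omega$ in $P_\xi$. At limits this holds because $V_{\sigma_\xi}^{P_\xi}$ generates $i_\xi$. It passes from a fork $\xi$ to $P_{\xi+1}$ and $P_\xi^*$ by closure. At a switch we cover the functions in $P^*_\zeta$ and the arguments in $P_\xi$, noting that the latter cover can be taken in $S$.

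Now suppose $\langle[h_k,z_k]\mid k<\omega\rangle$ is $\in$-descending. Cover the $h_k$ by a sequence $\langle g_\alpha\mid\alpha<\theta\rangle\in P^*_\zeta$ with $\theta<\beta_\zeta$, and cover the $z_k$ by an element of $S$. The relation $g_\alpha(y)\in g_{\alpha'}(y')$ between pairs $(\alpha,y)$ and $(\alpha',y')$ is some $X\in R_\zeta$. In $V^{P^*_\zeta}_{\eta^*_\zeta}$ the restriction of $X$ to any set has a rank function. So the same is true of $E(X)$ in $S$, a contradiction.
\end{proof}

We need some terms for the shape of a tree. For a kept fork $\zeta$ we introduce a symbol $\zeta^*$, whose model is $P^*_\zeta$. Let $\xi\leq\xi'$, and let $\zeta$ be the largest node with $\zeta\leq\xi$ and $\zeta\leq_\T\xi'$. If $\zeta=\xi$, the \emph{origin of $\xi'$ at $\xi$} is $\xi$. Otherwise the branch to $\xi'$ leaves $\zeta$ by a switch, and the origin is $\zeta^*$. In both cases the model of the origin embeds canonically into $P_{\xi'}$.

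A \emph{ladder} is an increasing sequence $\langle\xi_n\mid n<\omega\rangle$, cofinal in the length of $\T$, with $\xi_0=0$. It determines a tree of height at most $\omega$, whose \emph{vertices} are the $\xi_n$ and the $\zeta^*$. The parent of $\xi_{n+1}$ is its origin at $\xi_n$. If $\xi_n\leq\zeta<\xi_{n+1}$, the parent of $\zeta^*$ is the origin of $\zeta$ at $\xi_n$. Each edge $e\to e'$ carries an embedding $i_{ee'}$. A \emph{ranking} assigns an ordinal $r_e$ to each vertex, and an edge \emph{descends} if $r_{e'}<i_{ee'}(r_e)$. A cofinal branch $b$ is \emph{certified} if, for some ladder contained in $b$ and some ranking, all edges between starred vertices descend. This is a form of the continuous illfoundedness of Martin and Steel \cite{martin-steel94}.

\begin{thm}\label{thm:countable}
Every fork tree on $V$ of countable limit length has exactly one wellfounded cofinal branch, and this branch is certified.
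\end{thm}

Uniqueness and existence of branches can both fail for general iteration trees \cite{neeman-steel06}, and we will use the closure of forks and targets throughout.

We prove \ref{thm:countable} by induction on the length $\lambda$ of $\T$. For each limit $\xi<\lambda$ fix a ladder and a ranking which certify the branch below $\xi$. Let $\Theta_0$ exceed these ordinals and the ranks of all extenders, targets and generating sets of $\T$. Let $\Theta$ be a $\beth$-fixed point of cofinality greater than $|V_{\Theta_0+\omega}|$, so that all our embeddings fix $\Theta$. \emph{When a set from $V$ is used in a model of the tree, we mean its image in that model.}

Elements of $V_{\Theta+1}$ are called \emph{parameters}. Tuples of parameters, and partial functions from $V_\Theta$ to $V_{\Theta+1}$, are coded as parameters. For a parameter $Y$ we write $x\models Y$ if $x$ satisfies some formula in $Y$. A \emph{state at $\xi$} is an $\omega$-sequence from $V_\Theta^{P_\xi}$ which is $\beta_\xi$-generic over $P_\xi$. It may lie in a forcing extension of $V$. The parameter \emph{expressing} $\varphi(\cdot,p)$ is the set of all $\chi\in V_\Theta$ which guarantee $\varphi(\cdot,p)$. If $Y$ is this set as computed in $P_\xi$, then by \ref{prop:solovay}, for every state $x$ at $\xi$,
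$$x\models Y\iff P_\xi[x]\models\varphi(x,p).$$

Let $\X$ be a countable elementary submodel of a sufficiently correct $V_\Omega$, containing all of these data. Let $\rho_\xi$ be the least limit ordinal $\rho\geq\sigma_\xi$ such that $V_\rho^{P_\xi}$ generates $i_\xi$. Let $a_\xi$ enumerate $\X\cap V^{P_\xi}_{\rho_\xi}$ in type $\omega$, and put
$$H_\xi=\{i_\xi(f)(a_\xi(k))\mid f\in V,\ k<\omega\}.$$
Then $\X\cap P_\xi\subseteq H_\xi\prec P_\xi$. Every $\omega$-sequence in $V$ of elements of $H_\xi$ is computed coordinatewise from $a_\xi$ and the image of a single set in $V$. We say that it is \emph{read off} $a_\xi$.

Let $\langle f_k\mid k<\omega\rangle$ list the functions in $\X\cap V_\Theta$. For a fork $\zeta$ let $w_\zeta$ consist of $\eta^*_\zeta$ and the partial function
$$(k,b)\mapsto i_\zeta(f_k)(b)\qquad(k<\omega,\ b\in V^{P_\zeta}_{\rho_\zeta}),$$
restricted to the arguments whose value is in $P^*_\zeta$. Then $w_\zeta\in H_\zeta$, and $w_\zeta\in V_\Theta^{P^*_\zeta}$ by closure. We write $\eta(w)$ for the first component of such a pair $w$, and we assume that it is a limit ordinal.

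The next lemma says that a statement about a later model can be evaluated in the present one, provided that each earlier fork supplies one subset of its $V_{\eta^*}$. Indices $\zeta$ in lists range over kept forks.

\begin{lemma}[Transfer]\label{lemma:transfer}
Let $\xi<\xi'<\lambda$ and $h:V_{\Theta+1}\to V_{\Theta+1}$. For each kept $\zeta\in[\xi,\xi')$ let $F_\zeta\in H_\zeta$ map $V^{P_\zeta}_{\Theta+1}$ into $V^{P_{\zeta+1}}_{\beta_{\zeta+1}}$. Then there are functions $\Psi$ and $\Psi_\zeta$ in $V$, for kept $\zeta<\xi$, with $\Psi(p)\subseteq V_\Theta$ and $\Psi_\zeta(p,w)\subseteq V_{\eta(w)}$, such that the following holds in every forcing extension of $V$.

Let $p_\xi\in P_\xi$ and $p^*_\zeta\in P^*_\zeta$, for kept $\zeta<\xi$, be parameters. For $\zeta\in[\xi,\xi']$ let $p_\zeta\in P_\zeta$ be the image of the parameter of its origin at $\xi$. Let $v$ be an $\omega$-sequence from $V^{P_\xi}_{\beta_\xi}$. If
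$$x=(a_\xi,v,\langle\Psi_\zeta(p^*_\zeta,w_\zeta)\mid\zeta<\xi\rangle)$$
is a state at $\xi$, then
$$x'=(a_{\xi'},v,\langle F_\zeta(p_\zeta)\mid\xi\leq\zeta<\xi'\rangle)$$
is a state at $\xi'$, and $x'\models h(p_{\xi'})$ iff $x\models\Psi(p_\xi)$.
\end{lemma}

\begin{proof}
We use induction on $\xi'$.

\emph{Composition.} Suppose the lemma holds for $(\xi,\xi'')$ and for $(\xi'',\xi')$. Apply the second instance to get $\Psi'$ and $\Psi'_\zeta$. Apply the first with the functions
$$p\mapsto\bigl(F_\zeta(p),\Psi'_\zeta(J^*_\zeta(p),w_\zeta)\bigr)\qquad(\xi\leq\zeta<\xi''),$$
and with $\Psi'$ in place of $h$, after rearranging coordinates. This gives $\Psi''$ and $\Psi''_\zeta$. For $\zeta<\xi$ let $\Psi_\zeta$ code the pair of $\Psi'_\zeta$ and $\Psi''_\zeta$. The values of $\Psi'_\zeta$ are carried from $\xi$ to $\xi''$ as part of $v$, and $\Psi$ is $\Psi''$ after decoding. So it remains to treat single steps and limits.

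\emph{$\xi'=\xi+1$ and $\xi$ is a fork.} The fork, $F_\xi$ and $a_{\xi+1}$ are read off $a_\xi$. So $x'$ and $h(p_{\xi+1})=J_\xi(h(p_\xi))$ are defined in $P_\xi[x]$ from $x$, $p_\xi$ and the image of a set in $V$. Let $\Psi(p)$ express that the sequence so defined satisfies the parameter so defined. The sequence $x'$ has a name of size less than $\beta_\xi$ made of elements of $P_{\xi+1}$. This name is in $P_{\xi+1}$ by closure, so $x'$ is a state.

\emph{$\xi'=\xi+1$ and $\xi$ is a switch,} using $\zeta$ and $(S,E)$. Each $a_{\xi+1}(k)$ is represented by a function in $\X\cap V_\Theta^{P^*_\zeta}$ and an argument in $\X\cap S$. Hence
$$a_{\xi+1}(k)=i_E(w_\zeta)(n_k,b_k)(z_k)$$
for some $n_k<\omega$ and $b_k,z_k\in\X\cap S$. Let $t=(\langle n_k,b_k,z_k\mid k<\omega\rangle,v)$. Then $x'=\ev(i_E(w_\zeta),t)$ for an absolute operation $\ev$, and $t$ is read off $a_\xi$ and $v$. So $t$ is a sequence from $S$ which is $\beta_\xi$-generic over $P_\xi$, and by closure it has a name in $S$. Thus $t$ and $x'$ are $\beta_\xi$-generic over $P_{\xi+1}$. Put
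$$\Psi_\zeta(p,w)=\{\chi\in V_{\eta(w)}\mid\chi\text{ guarantees that }\ev(w,\cdot)\models h(p)\}.$$
By \ref{prop:solovay} in $P_{\xi+1}$, whose rank initial segment $S$ contains the name,
$$x'\models h(p_{\xi+1})\iff t\models E(\Psi_\zeta(p^*_\zeta,w_\zeta)).$$
As $E$ is read off $a_\xi$, the right side is a statement about $x$ in $P_\xi[x]$. Let $\Psi$ express it. The other forks supply $\emptyset$.

\emph{$\xi'$ is a limit.} Take the ladder and ranking fixed for $\xi'$. By composition we may assume that $\xi$ is on the ladder. Discard the earlier rungs, so that $\xi=\xi_0<_\T\xi_1<_\T\cdots$. Apply the induction hypothesis to $(\xi_n,\xi_{n+1})$, with parameters regarded as triples, using
$$h^n(p,U,Y)=Y,\qquad F^n_\zeta(p,U,Y)=\bigl(F_\zeta(p),\,J^*_\zeta(U)(\zeta,r_{\zeta^*},w_\zeta)\bigr).$$
The last entry is replaced by $\emptyset$ if it is not in $R_\zeta$. We obtain $\Psi^n$ and $\Psi^n_\zeta$. In $V$ define, by recursion on $r\leq\Theta_0$,
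$$U_p(\zeta,r,w)=\bigcup\bigl\{\{m\}\times\Psi^m_\zeta((p,U_p\rest r,\emptyset),w)\bigm| \zeta<\xi_m\bigr\},$$
where $U_p\rest r$ is the restriction to second arguments less than $r$. For $\zeta<\xi$ put $\Psi_\zeta(p,w)=U_p(\zeta,\Theta_0,w)$, and raise $r_{\zeta^*}$ to the image of $\Theta_0$. The edges leaving $\zeta^*$ after $\xi$ still descend.

Now let parameters be given as in the lemma, with $x$ a state. Put $p^*_\zeta=J^*_\zeta(p_\zeta)$ for $\zeta\geq\xi$, let $u_\zeta=U_{p^*_\zeta}(\zeta,r_{\zeta^*},w_\zeta)$ as computed in $P^*_\zeta$, and let
$$x_n=\bigl(a_{\xi_0},\dots,a_{\xi_n},v,\langle u_\zeta\mid\zeta<\xi_n\rangle,\langle F_\zeta(p_\zeta)\mid\xi\leq\zeta<\xi_n\rangle\bigr).$$
Thus $x_0=x$. As $\xi_n$ is a fork, the entries of $x_n$ lie in $V_{\beta_{\xi_n}}$ and are fixed by the later embeddings. At $\xi_n$, give $\zeta^*$ the parameter $(p^*_\zeta,U_{p^*_\zeta}\rest r_{\zeta^*},\emptyset)$. What it supplies is then the $n$th section of $u_\zeta$. Give $\xi_n$ the parameter $(p_{\xi_n},U_{p_{\xi_n}},Y)$, with $Y$ arbitrary. Because the edges between starred vertices descend, $F^n_\zeta$ returns $(F_\zeta(p_\zeta),u_\zeta)$ for each new $\zeta$. So, by induction on $n$, each $x_n$ is a state. Composing, we also get functions $\Phi^{nm}_p$ for $n\leq m$, defined in $V$ uniformly in $p$, such that for all parameters $Y\in P_{\xi_n}$,
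\begin{equation}\label{eq:step}
x_m\models i_{\xi_n\xi_m}(Y)\iff x_n\models\Phi^{nm}_{p_{\xi_n}}(Y).
\end{equation}

Let $x_\omega=\langle x_n\mid n<\omega\rangle$. For each infinitary formula $\varphi$ about $x_\omega$ we define a parameter $Y^n_p(\varphi)$ by recursion in $V$.
\begin{itemize}
\item If $\varphi$ is an atom, take the least $m\geq n$ such that it concerns an entry of $x_m$. Regard it as an atom about $x_m$, and let $Y^n_p(\varphi)=\Phi^{nm}_p(\{\varphi\})$.
\item $Y^n_p(\neg\varphi)$ expresses the failure of $Y^n_p(\varphi)$.
\item $Y^n_p(\bigvee\Gamma)=\bigcup_{m\geq n}\Phi^{nm}_p\bigl(\bigcup_{\varphi\in\Gamma}Y^m_p(\varphi)\bigr)$.
\end{itemize}
For all $n$ and all $\varphi\in P_{\xi_n}$ we have
\begin{equation}\label{eq:limit}
x_\omega\models i_{\xi_n\xi'}(\varphi)\iff x_n\models Y^n_{p_{\xi_n}}(\varphi).
\end{equation}
This is proved by induction on the rank of $i_{\xi_n\xi'}(\varphi)$. Atoms and negations are immediate. By \eqref{eq:step}, $x_n$ satisfies the parameter attached to $\bigvee\Gamma$ iff, for some $m\geq n$ and some $\varphi\in i_{\xi_n\xi_m}(\Gamma)$, $x_m$ satisfies the parameter attached to $\varphi$. Every member of $i_{\xi_n\xi'}(\Gamma)$ is the image of such a $\varphi$, so the induction hypothesis gives \eqref{eq:limit}.

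Every entry of $a_{\xi'}$ occurs in some $a_{\xi_n}$, so $x'$ is a fixed selection of entries of $x_\omega$. By renaming atoms, ``$x'\models h(p)$'' becomes a formula $\varphi_p$ about $x_\omega$. By \eqref{eq:limit}, $\Psi(p)=Y^0_p(\varphi_p)$ is as required.

It remains to show that $x'$ is a state. This resembles the Bukovsk\'y--Dehornoy theorem on iterated ultrapowers \cite{bukovsky77,dehornoy}. We apply \ref{prop:bukovsky} to $x_\omega$, $P_{\xi'}$ and $\sigma=\sigma_{\xi'}$. In $P_{\xi'}$, given $\Gamma$ and $(n,\B,q,\dot x)\in V_\sigma$, choose if possible a $\varphi\in\Gamma$ such that
$$q\Vdash_\B\dot x\models Y^n_{p_{\xi'}}(\varphi).$$
Let $\Gamma^-$ be the set of chosen formulas. Suppose $x_\omega\models\varphi$ with $\varphi\in\Gamma$. Take $n$ such that $\varphi$, $\Gamma$ and the choice function are in the range of $i_{\xi_n\xi'}$. Write $x_n=\dot x^g$, where $g\subseteq\B$ is generic over $P_{\xi_n}$ and $\B,\dot x\in V_{\beta_{\xi_n}}$. By \eqref{eq:limit}, a formula is chosen for $(n,\B,q,\dot x)$ for some $q\in g$. This formula is in the range of $i_{\xi_n\xi'}$, so $x_\omega$ satisfies it, again by \eqref{eq:limit}. Hence $x_\omega$ is $(\sigma+\omega)$-generic over $P_{\xi'}$, and $\sigma+\omega<\beta_{\xi'}$.
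\end{proof}

\begin{cor}\label{cor:states}
Every $\omega$-sequence in $V$ of elements of $V_\Theta^{P_\xi}$ is a state at $\xi$.
\end{cor}

\begin{proof}
Choose $\X$ to contain the sequence. By \ref{lemma:transfer} for $(0,\xi)$, the corresponding $a_\xi$ is a state, and the sequence is read off it.
\end{proof}

The next proof is a game in which the winner is forced to produce descending ordinals, while the loser repeats an ordinal at which a recursion has stabilised. The device is related to the local indiscernibles of Martin--Steel \cite{martin-steel89} and Neeman \cite{neeman}.

\begin{lemma}\label{lemma:unique}
A wellfounded cofinal branch $b$ of $\T$ is certified, and no other cofinal branch is wellfounded.
\end{lemma}

\begin{proof}
Take a ladder $\langle\xi_n\rangle$ in $b$. Apply \ref{lemma:transfer} to $(\xi_n,\xi_{n+1})$ with
$$h^n(U,Y)=Y,\qquad F^n_\zeta(U,Y)=J^*_\zeta(U)(\zeta,w_\zeta),$$
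the latter replaced by $\emptyset$ unless it is an $\omega$-sequence from $V^{P^*_\zeta}_{\eta^*_\zeta+2}$. Such sequences are in $P_{\zeta+1}$ by the definition of a fork. We obtain $\Psi^n$ and $\Psi^n_\zeta$, and we let $\Psi^n_\zeta$ be constantly $\emptyset$ for $\zeta\geq\xi_n$. By recursion on $r\in\ord$ define
$$U_r(\zeta,w)=\bigl\langle\{\Psi^m_\zeta((U_{r'},\emptyset),w)\mid r'<r\}\bigm| m<\omega\bigr\rangle.$$
These families of subsets of $V_{\eta(w)}$ increase with $r$. So $U_r$ is eventually constant, with value $U$ say.

Consider sequences $x=(a,\langle u_\zeta\mid\zeta<\xi_n\rangle)$. A \emph{choice} for $x$ is a sequence $c=\langle c_\zeta\mid\zeta<\xi_n\rangle$ with $c_\zeta\in u_\zeta(n)$. Let $\beta$ be obtained from $a$ in the way that $\beta_{\xi_n}$ is read off $a_{\xi_n}$. By recursion on $r$, let $Y^n_r$ express:
\begin{quote}
there is $r'<r$ such that every poset of rank less than $\beta$ forces that $(x,c)\models\Psi^n(U,Y^{n+1}_{r'})$ for every choice $c$.
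\end{quote}
These sets also increase with $r$. Fix $r^*$ from which on $U_r$ and all the $Y^n_r$ are constant. Let $x_0=a_0$.

Suppose first that $x_0\models Y^0_{r^*}$. Let $u_\zeta=U(\zeta,w_\zeta)$ and $x_n=(a_{\xi_n},\langle u_\zeta\mid\zeta<\xi_n\rangle)$. Then $c_\zeta=\Psi^n_\zeta((U,\emptyset),w_\zeta)$ defines a choice for $x_n$. By \ref{cor:states}, $(x_n,c)$ is a state, so $c$ lies in an extension of $P_{\xi_n}[x_n]$ by a poset of rank less than $\beta_{\xi_n}$. Thus if $x_n\models Y^n_r$ in $P_{\xi_n}$, then $(x_n,c)\models\Psi^n(U,Y^{n+1}_{r'})$ for some $r'<r$. By transfer, $x_{n+1}$ satisfies $Y^{n+1}$ at the ordinal $i_{\xi_n\xi_{n+1}}(r')$. Repeating this shows that $b$ is illfounded, a contradiction.

So $x_0\not\models Y^0_{r^*}$. Work in an extension of $V$ in which $\Theta$ is countable. We construct ordinals $r_{\zeta^*}$ such that, with $u_\zeta=U_{r_{\zeta^*}}(\zeta,w_\zeta)$ computed in $P^*_\zeta$, each $x_n=(a_{\xi_n},\langle u_\zeta\mid\zeta<\xi_n\rangle)$ is a state which fails $Y^n_{r^*}$. Given $x_n$, it also fails $Y^n_{r^*+1}$. So there is a choice $c$ such that $(x_n,c)$ is a state which fails $\Psi^n(U,Y^{n+1}_{r^*})$. For each $\zeta<\xi_n$ take $r'_\zeta<r_{\zeta^*}$ with
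$$c_\zeta=\Psi^n_\zeta((U_{r'_\zeta},\emptyset),w_\zeta).$$
Apply transfer with the parameters $(U_{r'_\zeta},\emptyset)$ and $(U,Y^{n+1}_{r^*})$. A new starred vertex gets the image of $r'_\zeta$ if its parent is $\zeta^*$, and the image of $r^*$ if its parent is $\xi_n$. Then $x_{n+1}$ is a state which fails $Y^{n+1}_{r^*}$.

In the resulting ranking all edges between starred vertices descend. Such a ranking is a branch through a tree of finite approximations which lies in $V$, so there is one in $V$. Thus $b$ is certified.

Finally let $b'\neq b$ be a cofinal branch. For large $n$ we have $\xi_n\notin b'$, so the later nodes of $b'$ have a starred origin at $\xi_n$. These origins form an infinite path of descending edges, and $b'$ is illfounded.
\end{proof}

\begin{lemma}\label{lemma:exist}
$\T$ has a wellfounded cofinal branch.
\end{lemma}

\begin{proof}
Suppose not, and fix any ladder $\langle\xi_n\rangle$. We first find a ranking in which all edges descend.

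Every function in $V$ from a set of reals into a model of $\T$ is a countable union of functions in that model. This follows by induction: use closure at forks, split the representing functions and the arguments at switches, and use countable cofinality at limits.

Each infinite path $\pi=\langle e_k\rangle$ from the root determines a cofinal branch, so its direct limit is illfounded. We can therefore choose ordinals $\gamma^\pi_k$ with $\gamma^\pi_{k+1}<i_{e_ke_{k+1}}(\gamma^\pi_k)$ for all $k$. (Multiply a descending sequence by $\omega$ and count down finitely between its terms.) Regard paths as reals. For $e$ of height $k$, write the function $\pi\mapsto\gamma^\pi_k$, on the paths through $e$, as an increasing union of functions $G^m_e$ in the model of $e$.

Consider the tree whose nodes are a finite path $e_0,\dots,e_n$ together with ordinal valued functions $\langle G^m_k\mid k,m\leq n\rangle$, bounded by a fixed large ordinal, such that $G^m_k$ has the domain of $G^m_{e_k}$, $G^m_k\subseteq G^{m+1}_k$, and $G^m_{k+1}<G^m_k$ wherever both are defined. This tree is wellfounded, since an infinite branch gives a path $\pi$ at which the values decrease forever. In the model of $e=e_n$, the image of this tree has the node $\langle i_{e_ke}(G^m_{e_k})\mid k,m\leq n\rangle$. Let $r_e$ be its rank. Then all edges descend.

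Choose $\Theta_0$, $\Theta$ and $\X$ so as to accommodate this ranking. Apply \ref{lemma:transfer} to $(\xi_n,\xi_{n+1})$ as follows. Let $F^n_\zeta(U)=J^*_\zeta(U)(\zeta,r_{\zeta^*},w_\zeta)$ if this is in $R_\zeta$, and $\emptyset$ otherwise. Let $h^n(U)$ express that the state satisfies $U(n+1,r)$, where $r$ is obtained from it in the way that $r_{\xi_{n+1}}$ is read off $a_{\xi_{n+1}}$. We obtain $\Psi^n$ and $\Psi^n_\zeta$.

Define $U$ by recursion on its second argument $r\leq\Theta_0$. First,
$$U(\zeta,r,w)=\bigcup\bigl\{\{m\}\times\Psi^m_\zeta(U\rest r,w)\bigm|\zeta<\xi_m\bigr\}.$$
Second, $U(n,r)$ expresses the following about $(a,k,u)$, where $k<\omega$, $u=\langle u_\zeta\mid\zeta<\xi_n\rangle$, and $c$ is the sequence of $n$th sections of the $u_\zeta$:
\begin{itemize}
\item if $k>0$, then $(a,(k-1,u),c)\models\Psi^n(U\rest r)$;
\item if $k=0$, then there is no $l<\omega$ with $(a,(l,u),c)\models\Psi^n(U\rest r)$.
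\end{itemize}
Let $u_\zeta=U(\zeta,r_{\zeta^*},w_\zeta)$, and let $t(n,k)$ be the assertion that
$$(a_{\xi_n},k,\langle u_\zeta\mid\zeta<\xi_n\rangle)\models U(n,r_{\xi_n}).$$
These sequences are states by \ref{cor:states}. Apply transfer, giving each vertex $e$ the parameter $U\rest r_e$. Since all edges descend, we get
$$t(n,k+1)\iff t(n+1,k),\qquad t(n,0)\iff\forall l\ \neg t(n+1,l).$$
Hence $t(n,0)$ holds iff $t(m,0)$ fails for all $m>n$. This is Yablo's paradox \cite{yablo}. If $t(n,0)$ holds, then $t(n+1,0)$ both fails and holds. So every $t(n,0)$ fails, and then $t(0,0)$ holds.
\end{proof}

This proves \ref{thm:countable}. We need it for long trees which do not belong to their base model.

\begin{thm}\label{thm:long}
Suppose $\kappa$ is strongly compact and $M$ is a definable inner model with ${}^{<\kappa}M\subseteq M$. Then every fork tree $\T$ on $M$ of limit length $\lambda$, with $\beta_0>\kappa$, has a wellfounded cofinal branch.
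\end{thm}

\begin{proof}
If $\cf(\lambda)\geq\kappa$, take $i:V\to N$ with critical point $\kappa$ and $\lambda'=\sup i``\lambda<i(\lambda)$. The branch of $i(\T)$ below $\lambda'$ is club in $\lambda'$, and $i``\lambda$ is $\omega$-closed. So $\{\xi\mid i(\xi)<_{i(\T)}\lambda'\}$ is a cofinal branch of $\T$. It is wellfounded because $\cf(\lambda)>\omega$.

Suppose $\cf(\lambda)<\kappa$. Let $\X$ be an elementary submodel of a sufficiently correct $V_\Omega$, of size less than $\kappa$ and closed under $\cf(\lambda)$-sequences, which contains $\cf(\lambda)$ as a subset and the parameters defining $M$ and $\T$. Let $I=\X\cap\lambda$. For $\xi\in I$ define $K_\xi\prec P_\xi$ as follows.
\begin{itemize}
\item $K_0=M$.
\item At a fork, $K_{\xi+1}=K_\xi\cap P_{\xi+1}$ and $K^*_\xi=K_\xi\cap P^*_\xi$.
\item At a switch, $K_{\xi+1}=\{[h,z]\mid h\in K^*_\zeta,\ z\in K_\xi\cap S\}$.
\item At a limit, $K_\xi$ is the union of the images of $K_\zeta$ for $\zeta\in I$ with $\zeta<_\T\xi$.
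\end{itemize}
By induction, $\X\cap P_\xi\subseteq K_\xi$, and $K_\zeta$ and $K_\xi$ agree on $V_{\beta_\zeta}$ for $\zeta<\xi$. The only point to check is at a switch. There $K^*_\zeta\cap R_\zeta=K_{\zeta+1}\cap R_\zeta=K_\xi\cap R_\zeta$, and so $K_{\xi+1}\cap S=K_\xi\cap S$. It follows that the transitive collapses of these classes form a fork tree $\bar\T$ on $M$, indexed by $I$. By induction and the closure of $M$, its data form a sequence in $M$.

Let $g\subseteq\Col(\omega,|\X|)$ be generic. This poset is smaller than all critical points, so forks and targets lift, and $\bar\T$ becomes a countable fork tree on $M[g]$ with the same ordinals. By \ref{thm:countable} it has a unique wellfounded cofinal branch there, which is in $M$ by homogeneity. This determines a cofinal branch $b$ of $\T$, and $b\in\X$ by closure. If $b$ were illfounded, $\X$ would contain a witness. Its terms would lie in the classes $K_\xi$, which is impossible.
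\end{proof}

\section{Forcing supercompactness}

By \ref{prop:reflecting}, Theorem \ref{thm:main} follows from the next two theorems.

\begin{thm}\label{thm:generic}
Suppose $\kappa$ is strongly compact and compactly reflecting. Then for every $\lambda>\kappa$ there are an extender embedding $j:V\to P$ with critical point $\kappa$ and $j(\kappa)>\lambda$, a poset $\Q\in V^P_{j(\kappa)}$, and a $P$-generic $g\subseteq\Q$ in $V$, such that $j\rest V_\lambda\in P[g]$.
\end{thm}

\begin{thm}\label{thm:radin}
If $\kappa$ satisfies the conclusion of \ref{thm:generic}, then some $\kappa^+$-c.c.\ poset of size at most $2^\kappa$ forces that $\kappa$ is supercompact.
\end{thm}

\subsection{Proof of Theorem \ref{thm:generic}}

Let $\iota=2^{|V_\lambda|^{<\kappa}}$ and $\Lambda=\iota^+$. Let $j_0:V\to M$ be the ultrapower by a fine $\kappa$-complete ultrafilter on $\powerset_\kappa\Lambda$, and let $\delta=j_0(\kappa)$. Then $\delta$ is compactly reflecting in $M$, and $\cf(\delta)>\Lambda$. Fix in $M$ an injection $s:\gamma\to j_0(V_\lambda)$, with $\kappa\leq\gamma<\delta$, whose range covers $j_0``V_\lambda$. The set we want to make generic is
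$$A=\{\alpha<\gamma\mid s(\alpha)\in j_0``V_\lambda\}.$$

At most $\iota$ subsets of $V^M_\delta$ have the form $j_0(f)(s)$. Cover them by an injective sequence $\langle Y_\alpha\mid\alpha<\gamma'\rangle\in M$ with $\gamma'<\delta$, and let $Z_*$ be the set of their indices. Put
$$D=\{((\alpha,z),y)\mid(z,y)\in Y_\alpha\},\qquad D_u=\{y\mid(u,y)\in D\}.$$

\subsubsection*{The poset.}
Work in $V^M_\delta$, with formulas about a set $\dot C$. A \emph{level} is an inaccessible cardinal which is not a limit of inaccessibles. Let $m=(\mu,R,X)$ with $X\in R$, and let $\varphi$ be a formula. The pair $(m,\varphi)$ is \emph{forbidden at the level $\nu$} if $m,\varphi\in V_\nu$ and $\varphi\in E(X)$ for some $\nu$-target $(S,E)$ for $(\mu,R)$. By taking a hull we can always find such a target of size $\nu$, so this depends only on $V_{\nu+1}$.

Let $T_\alpha$ be the conjunction of the formulas $\neg(m\in\dot C\wedge\varphi)$, over all pairs forbidden at levels below $\alpha$. Let $\B$ be the set of formulas $\varphi\in V_\delta$ such that $\varphi\wedge T_\alpha$ is satisfiable for all $\alpha<\delta$. Put $\varphi\leq\psi$ iff $\varphi\wedge\neg\psi\notin\B$. This preorder is definable over $V_\delta$.

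\subsubsection*{The iteration.}
We build a fork tree on $M$ of length $\Lambda+1$. As before, $\delta$, $D$ and $\B$ also denote their images. Each fork creates certain triples, called \emph{marks}, and each switch $\zeta$ selects a formula $\varphi_\zeta\in V_{\beta_\zeta}$. At stage $\xi$, let $C_\xi$ consist of $A$, the marks of the earlier forks already known to be kept, and the marks of $\xi-1$ if that is a fork. Let $Z_\xi$ be the closure of $Z_*\cup\{\varphi_\zeta\mid\zeta<\xi\}$ under pairing. Say that $u\in Z_\xi$ is \emph{settled at $\xi$} if $D^{P_\xi}_u\cap Z_\xi$ contains a formula true of $C_\xi$. A \emph{violation} at stage $\xi$ and level $\nu$ is a pair $(m,\varphi)$, forbidden at $\nu$ in $P_\xi$, such that $m\in C_\xi$ and $C_\xi\models\varphi$.

If there is no violation, $\xi$ is a fork. In $P_\xi$ take $\mu\leq\eta<\delta$ as in the definition of compact reflection for $D$, and use the fork of \ref{prop:fork}. We take $\mu=\beta_\xi$ above $\gamma$, $\gamma'$, $\sigma_\xi$, the ranks of the elements of $C_\xi$, the rank of a set generating $i_\xi$, and the images of the $\eta_\zeta$ for $\zeta<_\T\xi$. For each $u\in Z_\xi$ not settled at $\xi$ we create the mark
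$$m(\xi,u)=\bigl(\beta_\xi,\ R_\xi,\ J^*_\xi(D_u\cap V_{\eta_\xi})\bigr).$$

If there is a violation, $\xi$ is a switch. Let $\beta_\xi$ be the least level of a violation. Among all violations $(m,\varphi)$ at this level and all targets $(S,E)$ witnessing them, choose one with $S\cap\ord$ least. The mark $m$ belongs to a unique fork $\zeta$, which is kept. Let $P_{\xi+1}=\Ult(P^*_\zeta,E)$ and $\varphi_\xi=\varphi$.

Switches give wellfounded models by \ref{lemma:switch}, and at limits we use \ref{thm:long}. All the embeddings are continuous at $\delta$, so its images have cofinality greater than $\Lambda$, and there is always room for $\mu$. A mark of the fork $\zeta$ lies outside $V_{\beta_\zeta}$, and it lies in $V_{\beta_{\zeta+1}}$ iff $\zeta$ is kept. So $C_\xi\cap V_{\beta_\xi}$ never changes after stage $\xi$. The next claim shows that $\beta_\xi>\sigma_\xi$ also at switches.

\begin{claim}\label{claim:clean}
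At stage $\xi$ there is no violation at a level $\nu\leq\sigma_\xi$.
\end{claim}

\begin{proof}
A level is not a limit of inaccessibles, so $\nu\leq\beta_\zeta$ for some $\zeta<\xi$. If $\nu<\beta_\zeta$, the violation was present at stage $\zeta$, contrary to the choice made there. So $\nu=\beta_\zeta$. Then $\zeta$ is a switch, since at a fork $\beta_\zeta$ is measurable in $P_\zeta$. The violation is present at stage $\zeta+1$, with a target $(S',E')$ of size $\nu$. This target belongs to $S$, where $(S,E)$ is the target used at $\zeta$. Since $S$ is closed under ${<}\nu$-sequences in $P_\zeta$, $(S',E')$ witnesses a violation at stage $\zeta$. But $S'$ has smaller height than $S$.
\end{proof}

Let $b$ be the branch below $\Lambda$. Put $k=i_\Lambda$, $\sigma=\sigma_\Lambda$, $C=C_\Lambda$ and $Z=Z_\Lambda$. The images of the $\eta_\xi$ for $\xi\in b$ are cofinal in $\sigma$, so in $P_\Lambda$ we have
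\begin{equation}\label{eq:elem}
(V_\sigma,\in,D\cap V_\sigma)\prec(V_\delta,\in,D).
\end{equation}
By Claim \ref{claim:clean}, $C\models T_\alpha$ for all $\alpha<\sigma$. So by \eqref{eq:elem}, every formula in $V_\sigma^{P_\Lambda}$ which is true of $C$ belongs to $\B$.

\begin{claim}\label{claim:meet}
If $u\in Z$ and $D_u$ is a dense subset of $\B$ in $P_\Lambda$, then $D_u\cap Z$ contains a formula true of $C$.
\end{claim}

\begin{proof}
Suppose not. Then $m=m(\xi,u)$ is created at every sufficiently large $\xi\in b$. We show that $b$ leaves such a $\xi$ by a switch.

Otherwise $\xi+1\in b$. Then $\xi+1$ is a fork, so $\xi$ is kept and $m\in C$. Work in $P_{\xi+1}$, with $\eta'=J_\xi(\eta_\xi)$ and $e$ as in \ref{prop:fork}. The pair $(V_{\eta'},e\rest R_\xi)$ is a $\nu$-target for $(\beta_\xi,R_\xi)$ for all large levels $\nu<\eta'$, and $e$ sends the last entry of $m$ to $D_u\cap V_{\eta'}$. So $(m,\varphi)$ is forbidden at some level for every formula $\varphi\in D_u\cap V_{\eta'}$. Since $m,u\in V_{\eta'}$ and $V_{\eta'}$ is elementary in $(V_\delta,\in,D)$, the same holds for every formula in $D_u$. The embedding into $P_\Lambda$ fixes $m$ and $u$, so it holds in $P_\Lambda$ too. Then the condition ``$m\in\dot C$'' has no extension in $D_u$, contradicting density.

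So for every large $\xi\in b$, the next node of $b$ is $\xi'+1$ for a switch $\xi'$ which uses some mark $m(\xi,u_\xi)$. We have
$$\varphi_{\xi'}\in E\bigl(J^*_\xi(D_{u_\xi}\cap V_{\eta_\xi})\bigr)\subseteq D^{P_{\xi'+1}}_{u_\xi}.$$
Thus $u_\xi$ is not settled at $\xi$, but is settled at all later nodes of $b$. So $\xi\mapsto u_\xi$ is injective on a club in $\Lambda$. But $u_\xi\in\bigcup_{\zeta<\xi}Z_\zeta$ for limit $\xi$, and $|Z_\zeta|\leq\iota$. This contradicts Fodor's lemma.
\end{proof}

Now let
$$H=\{k(j_0(f))(k(s),z)\mid f\in V,\ z\in Z\}\prec P_\Lambda.$$
By the definition of $D$, every subset of $V_\delta$ in $H$ is $D_u$ for some $u\in Z$. Applying this to singletons and using \eqref{eq:elem}, we get $H\cap V_\delta\subseteq V_\sigma$. So the formulas in $H\cap V_\delta$ which are true of $C$ form a filter on $\B\cap H$. By Claim \ref{claim:meet}, it meets every dense set in $H$.

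Let $\pi:H\to P_1$ be the transitive collapse. Put $j_1=\pi\circ k\circ j_0$ and $\Q=\pi(\B)$, and let $g$ be the image of the filter. Then $g\in V$ is $P_1$-generic, and $\crit(j_1)=\kappa$ because $\kappa\subseteq H$ and $\gamma\in H$. We have $A\subseteq H$, since the index of $j_0(x)$ is definable from $k(s)$ and $k(j_0(x))$. The set $\bar A=\pi``A$ is read from the atoms in $g$, and with $s_1=\pi(k(s))$ we have $j_1``V_\lambda=s_1``\bar A$.

Finally, let $i:P_1\to P$ be the ultrapower of $P_1$ by a normal measure on $j_1(\kappa)$, and let $j=i\circ j_1$. As $\Q\subseteq V^{P_1}_{j_1(\kappa)}$, we have $\Q\in V^P_{j(\kappa)}$, and $g$ is $P$-generic. Moreover $j``V_\lambda=i(s_1)``\bar A\in P[g]$, and collapsing this set gives $j\rest V_\lambda$. It has size less than $j(\kappa)$ in $P[g]$, where $j(\kappa)$ is inaccessible, so $\lambda<j(\kappa)$. \qed

\subsection{Proof of Theorem \ref{thm:radin}}

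We use a version of Radin forcing \cite{radin,gitik} with guiding generics, as in \cite{cummings}. The difference is that a point of the generic sequence acquires its filter only after a preliminary forcing.

The following notions are defined together, by recursion on the inaccessible $\nu$.

An \emph{item} is a tuple $y=(\nu_y,\Q_y,\dot F_y,q_y)$, where $\nu_y$ is inaccessible and $q_y\in\Q_y$ forces that $V_{\nu_y+1}$ is unchanged and that $\dot F_y$ is a good $\nu_y$-filter. An item is extended by strengthening $q_y$. It is \emph{above} a set $z$ if $z\in V_{\nu_y}$. Let $I_\nu$ be the poset of items in $V_\nu$. A \emph{$\nu$-filter} is a possibly improper filter in the algebra of regular open subsets of $I_\nu$ which contains $\{y\mid\nu_y>\beta\}$ for all $\beta<\nu$.

For a $\nu$-filter $F$, the conditions of $\R(F)$ are the sequences
$$(y_0,A_0)\cat\cdots\cat(y_{n-1},A_{n-1})\cat A_n$$
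such that $y_i\in I_\nu$, $q_{y_i}\Vdash\check A_i\in\dot F_{y_i}$, $A_n\in F$, and $y_{i+1}$ and all members of $A_{i+1}$ are above $y_i$. The part before $A_n$ is the \emph{stem}. To extend a condition we may extend its items, shrink its sets, and insert just before position $i\leq n$ new pairs $(y,B)$ with $y\in A_i$ and $B\subseteq A_i$. We call $F$ \emph{good} if, whenever $\beta<\nu$ and $A\in F$ consists of items above $\beta$, the stemless condition $A$ forces that $V_{\beta+1}$ is unchanged.

Conditions with the same stem are compatible, so $\R(F)$ is $\nu^+$-c.c., and it has size at most $2^\nu$. Below $d\cat(y,B)\cat A$, it is equivalent to
\begin{equation}\label{eq:factor}
\bigl(\Q_y/q_y\ast\R(\dot F_y)/(d\cat B)\bigr)\times\R(F)/A.
\end{equation}

A \emph{guide} for a good $\kappa$-filter $F$ is a triple $(j,g,t)$ as follows: $j:V\to P$ is an extender embedding with critical point $\kappa$, $t=(\kappa,\Q,\dot F)\in V^P_{j(\kappa)}$, $g\in V$ is $P$-generic for $\Q$, $V_{\kappa+\omega}\subseteq P[g]$, and $\dot F^g=F$. By hypothesis, every good $\kappa$-filter has guides. Since $V_{\kappa+1}\subseteq P\subseteq P[g]\subseteq V$, the tuple $(t,q)$ is an item of $P$ for some $q\in g$. The guide determines an ultrafilter on the regular open sets,
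$$U=\{A\mid(t,q)\in j(A)\text{ for some }q\in g\}.$$
By genericity and regularity, $U$ is $\kappa$-complete and is closed under the diagonal intersections $\{y\mid y\in A_d\text{ for all }d\in V_{\nu_y}\}$. For regular open $A$ put
$$A^\circ=\{y\in A\mid q_y\Vdash A\cap V_{\nu_y}\in\dot F_y\}.$$
If $A\in F\cap U$, then $A^\circ\in U$, because $j(A)\cap V_\kappa=A$. We write $\overline W$ for the regular open set generated by an open set $W$.

Let $F_0$ be the improper $\kappa$-filter. Given $F_\alpha$, choose if possible a guide for it whose ultrafilter $U_\alpha$ does not include $F_\alpha$, and let $F_{\alpha+1}=F_\alpha\cap U_\alpha$. Take intersections at limits. The next two claims show inductively that each $F_\tau=\bigcap_{\alpha<\tau}U_\alpha$ is good, so that the definition makes sense.

\begin{claim}\label{claim:prikry}
Every sentence $\varphi$ of the forcing language of $\R(F_\tau)$ is decided by a stemless condition.
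\end{claim}

\begin{proof}
Call a stem $d$ \emph{positive} if $d\cat A_d\Vdash\varphi$ for some $A_d$. Let $A_*\in F_\tau$ be the diagonal intersection of these sets. Let $W_d$ be the open set of those $y$ for which some $d\cat(y,B)$ is a positive stem. We show:
\begin{equation}\label{eq:positive}
\text{if }\overline{W_d}\in U_\alpha\text{ for some }\alpha<\tau,\text{ then }d\text{ is positive.}
\end{equation}
This suffices. Indeed, by \eqref{eq:positive} the complement of $\overline{W_d}$ is in $F_\tau$ for each non-positive $d$. If the empty stem is not positive, then no extension of the diagonal intersection of these complements has a positive stem, so this intersection forces $\neg\varphi$.

To prove \eqref{eq:positive}, let $(j,g,t)$ be the guide for $F_\alpha$. There are $q\in g$ and $B$ such that $d\cat((t,q),B)$ is positive for $j(\varphi)$ in $P$. Then $B\in F_\alpha$. Put
\begin{align*}
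W&=\{y\mid d\cat(y,B\cap V_{\nu_y})\text{ is a positive stem}\},\\
W^+&=\{y\mid q_y\Vdash X^\circ\cap W\neq\emptyset\text{ for all }X\in\dot F_y\}.
\end{align*}
Then $\overline W\in U_\alpha$, and $B^\circ\in U_\beta$ for $\beta<\alpha$. If $\alpha<\beta\leq\tau$ and $X\in F_\beta$, then $X^\circ\in U_\alpha$, so $X^\circ$ meets $W$. Hence $W^+\in U_\beta$ for $\alpha<\beta<\tau$. So the set $A$ of items above $d$ in $A_*\cap\overline{B^\circ\cup W\cup W^+}$ belongs to $F_\tau$. We show that $d\cat A\Vdash\varphi$.

Let $d'\cat(y_0,B_0)\cat\cdots\cat(y_{n-1},B_{n-1})\cat B_n$ extend $d\cat A$, where $d'$ is the part corresponding to $d$. After extending the items we may assume that each $y_l$ is in $B^\circ\cup W\cup W^+$. Let $i$ be least with $y_i\notin B^\circ$, or $i=n$ if there is none. For $l<i$ shrink $B_l$ to $B_l\cap B$. If $i<n$ and $y_i\in W$, put $y=y_i$ and shrink $B_i$ to $B_i\cap B$. Otherwise $y_i\in W^+$ or $i=n$, so there is $y\in B_i^\circ\cap W$. In this case insert $(y,B_i\cap B\cap V_{\nu_y})$ before position $i$, and shrink $B_i$ to the items above $y$. In both cases the result extends $d^+\cat A_{d^+}$, where $d^+=d\cat(y,B\cap V_{\nu_y})$ is positive. So it forces $\varphi$.
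\end{proof}

\begin{claim}
$F_\tau$ is good.
\end{claim}

\begin{proof}
Let $A\in F_\tau$ consist of items above $\beta$, let $p\leq A$, and let $\dot z$ name a subset of $V_\beta$. By \eqref{eq:factor}, below $p$ the forcing is a product $L_0\times\dots\times L_{n-1}\times\R(F_\tau)/A_n$, where
$$L_i=\Q_{y_i}/q_{y_i}\ast\R(\dot F_{y_i})/A_i.$$
By the definition of an item, $L_0$ adds no subsets of $V_\beta$, and $L_{i+1}$ adds no subsets of $V_{\rank(y_i)+\omega}$. So $L_{i+1}$ adds no $L_0\times\dots\times L_i$-names for subsets of $V_\beta$. By induction, $L=\prod_{i<n}L_i$ adds no subsets of $V_\beta$. Now regard $\dot z$ as an $\R(F_\tau)/A_n$-name for an $L$-name, that is, for a subset of $L\times V_\beta$. By Claim \ref{claim:prikry} and $\kappa$-completeness, we can shrink $A_n$ so as to decide this subset. The resulting condition forces $\dot z\in V$.
\end{proof}

The sequence of the $F_\alpha$ is strictly decreasing, so it ends with a good $\kappa$-filter $F$ which is included in the ultrafilter of \emph{every} guide for $F$. This plays the role of a repeat point. We show that $\R=\R(F)$ forces $\kappa$ to be supercompact.

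Let $d\cat A\in\R$, and let $\lambda>\kappa$ be a $\beth$-fixed point such that $V_\lambda$ satisfies a large finite fragment of ZFC. Take a guide $(j,g,t)$ for $F$ with $j\rest V_\lambda\in P[g]$ and $j(\kappa)>\lambda$. Since $P[g]\subseteq V$, the domain of $j\rest V_\lambda$ is $V_\lambda^{P[g]}$. Also, for every $X\in F$ there is $q\in g$ with $(t,q)\in j(X)$. Some condition in $g$ forces these facts over $P$. So, by the elementarity of $j$, there are in $V$ an item $y=(\nu,\Q,\dot F,q)\in A^\circ$ above $d$, an ordinal $\bar\lambda<\kappa$, and a $\Q$-name $\dot e$, such that $q$ forces:
\begin{enumerate}
\item $\dot e$ is an elementary embedding from the $V_{\bar\lambda}$ of the extension into $\check V_\lambda$, with critical point $\nu$, $\dot e(\nu)=\kappa$ and $\dot e(\dot F)=\check F$;
\item for every $X\in\dot F$ there is $q'$ in the generic filter with $(\nu,\Q,\dot F,q')\in\dot e(X)$.
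\end{enumerate}
As $|\Q|<\kappa$, fewer than $\kappa$ members of $F$ are possible values of $\dot e$. Let $A'\subseteq A$ be a member of $F$ included in all of them and consisting of items above $y$ and $\bar\lambda$. Then $p=d\cat(y,A\cap V_\nu)\cat A'$ extends $d\cat A$.

Let $G\ni p$ be generic. Factor it by \eqref{eq:factor} as $(\bar g\ast\bar G)\times G'$, and let $e=\dot e^{\bar g}$. Since $F$ is good, $G'$ adds no names for the first factor that denote elements of $V_{\bar\lambda}$. Hence
$$V_{\bar\lambda}^{V[G]}=V_{\bar\lambda}^{V[\bar g][\bar G]}=V_{\bar\lambda}^{V[\bar g]}[\bar G].$$
Suppose $d'\cat X\in\bar G$ extends $d\cat(A\cap V_\nu)$. By (2), there is $q'\in\bar g$ such that $y'=(\nu,\Q,\dot F,q')\in e(X)$ and $d'\cat(y',X)\cat A'\in G$. We have $X=e(X)\cap V_\nu$ and $A'\subseteq e(X)$. So this condition extends $d'\cat e(X)=e(d'\cat X)$. Thus $e``\bar G\subseteq G$, and $e$ lifts to
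$$e:V_{\bar\lambda}^{V[G]}\to V_\lambda[G]=V_\lambda^{V[G]}.$$
By density there is such an embedding for every $\lambda$ as above, in every generic extension. By \ref{prop:magidor}, $\kappa$ is supercompact in $V[G]$. \qed

\section{Consequences and questions}

\begin{cor}
The following are equiconsistent over ZFC.
\begin{enumerate}
\item There is a supercompact cardinal.
\item The least strong cardinal is strongly compact.
\item Some cardinal is both strong and strongly compact.
\item Some strongly compact cardinal $\kappa$ is $(\kappa+5)$-strong.
\end{enumerate}
\end{cor}

\begin{proof}
Apter and Cummings \cite{apter-cummings} obtain a model of (2) from (1). Clearly (2) implies (3), and (3) implies (4). By \ref{thm:main}, (4) gives a forcing extension satisfying (1).
\end{proof}

\begin{cor}
Every measurable limit of strongly compact cardinals is supercompact in a set forcing extension.
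\end{cor}

\begin{proof}
Such a cardinal is strongly compact \cite{menas74}, so \ref{thm:main} applies.
\end{proof}

\begin{cor}\label{cor:wfsc}
If $\delta$ is Woodin for strong compactness, then a poset in $V_\delta$ forces that $\delta$ is Woodin and that $V_\delta$ is a model of ZFC with a supercompact cardinal.
\end{cor}

\begin{proof}
By \cite[Section 3]{dimopoulos}, $\delta$ is Woodin, and some $\kappa<\delta$ is both ${<}\delta$-strong and ${<}\delta$-strongly compact. Apply \ref{thm:main} in $V_\delta$. Small forcing preserves Woodin cardinals.
\end{proof}

In \cite{dimopoulos} it is recalled as an open problem whether GCH can be forced in the presence of a strongly compact cardinal without assuming supercompactness. Viale and Weiss \cite{viale-weiss} showed that a standard iteration forcing PFA requires a strongly compact cardinal, and it is natural to ask how much more is needed. For our cardinals both can be forced.

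\begin{cor}
If $\kappa$ is as in \ref{thm:main}, then there is a class forcing extension in which GCH holds and $\kappa$ is strongly compact, and there is a set forcing extension in which Martin's Maximum holds and $\kappa=\omega_2$.
\end{cor}

\begin{proof}
Make $\kappa$ supercompact, and then use the forcing of \cite{menas76} or of \cite{fms}.
\end{proof}

Each fork in the proof of \ref{thm:generic} uses a new partially strongly compact cardinal, lying above the posets produced at earlier limit stages. We do not know how to use $\kappa$ itself repeatedly in their place.

\begin{qst}
Is every strongly compact cardinal supercompact in a forcing extension? In particular, is this so when it is the least measurable cardinal?
\end{qst}

By \ref{cor:wfsc} and \cite{dimopoulos}, the strength of a Woodin for strong compactness cardinal lies between that of a Woodin cardinal $\delta$ with one ${<}\delta$-supercompact cardinal and that of one with unboundedly many. Our forcing adds Prikry sequences, so we cannot simply repeat it at a larger cardinal and keep the smaller one supercompact.

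\begin{qst}
Is a Woodin for strong compactness cardinal equiconsistent with a Woodin cardinal $\delta$ which is a limit of ${<}\delta$-supercompact cardinals?
\end{qst}

\end{document}
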